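\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\title{Polynomial-time estimation of mixtures of log-linear models\\ for categorical data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mixtures of pairwise log-linear models describe categorical data through a few latent groups, each with its own association structure. Their likelihood is non-convex and involves sums over exponentially many cells, so it is unclear whether they can be fitted when there are many variables. This article proves that they can. For any fixed number of components, number of levels and bound on the total interaction strength at a variable, every such mixture on $p$ variables can be estimated within total variation distance $\varepsilon$, with running time and sample size polynomial in $p$ and $1/\varepsilon$. The graphs may be unknown and complete, the dependence may be long-range, and no separation of the components or lower bound on their weights is needed. The estimate is itself a mixture of log-linear models, selected by a composite likelihood. In particular, mixtures of a fixed number of bounded-width Ising or Potts models are learnable in polynomial time at any temperature.
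\end{abstract}

\section{Introduction}

A questionnaire with a few dozen items already defines a contingency table with far more cells than any study has subjects. A useful model for such a table must have few parameters, and it must be possible to estimate them without visiting every cell. Two classical families are known to meet both requirements.

The first consists of log-linear models with pairwise interactions, also called Ising and Potts models. Bresler (2015) showed that Ising models of bounded degree can be learned efficiently without correlation decay. Vuffray et al.\ (2016), Klivans and Meka (2017) and Wu et al.\ (2019) sharpened and extended this result. The standard assumption is now bounded \emph{width}: the absolute values of the coefficients involving any one variable have a bounded sum.

The second consists of latent class models, in which the variables are independent within each group (e.g.\ Dunson and Xing, 2009). Feldman et al.\ (2008) proved that these can be learned in polynomial time for any fixed number of classes, with no separation assumption. Moitra and Valiant (2010) obtained the analogous theorem for Gaussian mixtures.

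Aliverti and Dunson (2020) proposed to combine the two families by giving each latent group a pairwise log-linear model, and they fitted the combination through a composite likelihood. Much less is known in this setting. Dikmen (2015) studied pseudo-likelihood for these mixtures empirically, and Miao et al.\ (2023) examined their identifiability. Anandkumar et al.\ (2012) recover tree approximations of the components under rank conditions, when the union of the graphs has sparse separators. Koehler et al.\ (2024) learn a single Ising model of approximately low rank by viewing it as a mixture. Sood and Shah (2026) treat two components with common interactions, when the label sequence belongs to a known small class, which excludes independent labels. To our knowledge, no polynomial-time method has been published for general mixtures of even two bounded-width models.

In this article we give such a method for every fixed number of components. The main obstacle is that a conditional probability within a component depends on the exponential of an unknown linear form in all the other variables. Polynomial approximation, used for a single model by Jayakumar et al.\ (2026), needs a degree that grows with the accuracy, and hence superpolynomially many monomials. We show that calibrated forecasts of small conditional tables identify a polynomial number of monomials that suffice.

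Several ingredients are borrowed. The forecasts come from the multicalibration algorithm of H\'ebert-Johnson et al.\ (2018). Our elimination operators build on interaction screening (Vuffray et al., 2016) and are discrete relatives of those of Liu and Moitra (2021). The plan of listing candidates and then selecting one follows Feldman et al.\ (2008), and grouping components at a gap between scales follows Moitra and Valiant (2010).

\section{Methods}

\subsection{Log-linear models}

Let $V=\{1,\dots,p\}$, $p\ge2$, index variables with levels $0,\dots,d-1$. A \emph{potential} on $T\subseteq V$ is a function
\[
q(x)=\sum_{j\in T}\theta_j(x_j)+\sum_{\{j,k\}\subseteq T}\theta_{jk}(x_j,x_k)
\]
in the corner parametrisation, so that a coefficient vanishes when one of its arguments is $0$. The $\theta_j(a)$ are the \emph{main effects}, with support $\{j\}$, and the $\theta_{jk}(a,b)$ are the \emph{interactions}, with support $\{j,k\}$. We write $\pi(q)$ for the probability table proportional to $e^q$. The \emph{width} of $q$ is
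\[
\max_j\Big\{\max_a|\theta_j(a)|+\sum_{k\ne j}\max_{a,b}|\theta_{jk}(a,b)|\Big\}.
\]
We observe independent draws from
\begin{equation}\label{model}
P=\sum_{h=1}^H\nu_hP_h,\qquad P_h=\pi(q_h),
\end{equation}
where the weights $\nu_h$ are arbitrary and each $q_h$ is a potential on $V$ of width at most $\lambda$, with $\lambda\ge1$.

\begin{theorem}\label{main}
Fix $H$, $d$ and $\lambda$. There are a constant $C$ and a randomised algorithm with the following property. Given $\varepsilon\in(0,1/2)$ and $(p/\varepsilon)^C$ observations from any mixture \eqref{model}, it runs in time $(p/\varepsilon)^C$ and returns the weights and coefficients of a mixture $\hat P$ of at most $H$ pairwise log-linear models of width at most $\lambda+1$. With probability at least $1-\varepsilon$:
\begin{enumerate}
\item[(i)] $\|\hat P-P\|_1\le\varepsilon$;
\item[(ii)] there is a set $B$ of at most $C$ variables such that every component with $\nu_h\ge\varepsilon$ agrees within $\varepsilon$ with some fitted component, in all coefficients not involving $B$.
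\end{enumerate}
\end{theorem}

Part (i) controls all marginal tables at once. The exceptional set in (ii) cannot be avoided: if the components differ only at one isolated variable, only the average of its distributions is identified.

Below, $c$ and $C$ are positive constants depending on $H,d,\lambda$ and on other parameters declared fixed. Running times count arithmetic operations. Each random step uses enough fresh observations that all steps succeed together with probability $1-\varepsilon$. We often use the following consequence of bounded width:
\begin{equation}\label{flip}
P_h(x')\le e^{2\lambda}P_h(x)\quad\text{if $x$ and $x'$ differ in one variable.}
\end{equation}

\subsection{Conditional tables}

Fix a set $T$ of boundedly many variables. Given the label $h$ and the values $y$ of the other variables, $X_T$ has distribution $\pi(q_h^y)$. The potential $q_h^y$ has the interactions of $q_h$ within $T$, and main effects $\theta_{h,j}(a)+\sum_{k\notin T}\theta_{h,jk}(a,y_k)$. Our first aim is to compute from $y$ a list of $H$ potentials, one of which is close to $q_h^y$.

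Call a potential \emph{admissible} if its coefficients lie in $[-\Lambda,\Lambda]$, where $\Lambda=\lambda+1$. Let $z(q)$ be the vector of exponentials of the coefficients of a potential, or of a tuple of potentials. Since a few variables may be unidentified, we use a trimmed distance. Let $\rho_t(q,q')$ be the $(t+1)$th largest, over $j\in T$, of $\max_a|\theta_j(a)-\theta'_j(a)|$, and zero if $|T|\le t$. For a collection $b$ of potentials, $\rho_t(q,b)$ is the minimum over its members.

In the next two lemmas, $\mu$ is a finite measure on a finite set. Each point carries a label $h$ and a tuple $q=(q_1,\dots,q_H)$ of admissible potentials on $T$. A fixed table $v$ is \emph{$\zeta$-calibrated} for a function $\phi$ if
\[
\Big\|\int\phi\,\{\pi(q_h)-v\}\,d\mu\Big\|\le\zeta .
\]
All the lemmas of this section are proved in the Appendix.

\begin{lemma}\label{lists}
For each $t\ge0$ there are integers $s\ge t$ and $\kappa\ge1$, depending only on $H,d,\lambda,t$, with the following property. For each size of $T$ there are a degree $D_0$ and a rule assigning to each table $v$ a distribution $\beta_v$ on admissible $H$-tuples. Let each point also carry an admissible tuple $\tilde q$ with the same interactions as $q$. If $v$ is $\zeta$-calibrated for all monomials of degree at most $D_0$ in $z(\tilde q)$, and $\int\rho_t(q_h,\tilde q_h)\,d\mu\le\zeta$, then
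\[
\iint\rho_s(q_h,b)^\kappa\,d\mu\,d\beta_v(b)\le C\zeta .
\]
If $v$ has entries in $[0,1]$, the rule can be computed in time polynomial in $1/\zeta'$, at the price of adding $\zeta'\int d\mu$ to this bound.
\end{lemma}

To apply this lemma we need computable approximations $z(\tilde q)$ of the exponentials of the main effects. The next lemma is the central step. When the variables of $T$ interact weakly with one another, calibration forces most main effects to concentrate near boundedly many values. A polynomial of fixed degree can then approximate the exponential very accurately where it matters. Let $s_0,\kappa_0$ be the constants of Lemma~\ref{lists} for $t=0$.

\begin{lemma}\label{weak}
There is $t_*=t_*(H,d,\lambda)$ such that, for each $A\ge1$ and each size of $T$, the following holds for some $D$. Let $0<\delta\le1/2$ and $m>0$. Suppose that
\begin{enumerate}
\item[(a)] the main effects of $q$ lie in $[-\lambda,\lambda]$, and its interactions are the same at every point and lie in $[-\delta,\delta]$;
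\item[(b)] $\int\rho_{s_0}(q_h,b^\circ)^{\kappa_0}d\mu\le m$ for some admissible $H$-tuple $b^\circ$;
\item[(c)] some table $v$ is $m\delta^{A+1}$-calibrated for all monomials of degree at most $D$ in the main effects of $q$.
\end{enumerate}
Then there is a univariate polynomial $\psi$, with degree and coefficients bounded by $D$, such that replacing every main effect $\theta$ by $\log\psi(\theta)$ gives an admissible $\tilde q$ with $\int\rho_{t_*}(q_h,\tilde q_h)\,d\mu\le m\delta^A$.
\end{lemma}

It is essential that $t_*$ depends neither on $A$ nor on the size of $T$. From now on, $s$ and $\kappa$ are the constants of Lemma~\ref{lists} for $t=t_*$, unless stated otherwise.

\subsection{Dictionary construction}

A \emph{cell monomial} is a product of indicators $\one(x_j=a)$, $a\ne0$, and a \emph{dictionary} $\cD$ is a set of cell monomials containing $1$. The dictionary has \emph{error} $e_h\le1$ for component $h$ if, for every variable $i$ and level $a$, the function
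\begin{equation}\label{odds}
\exp\Big\{\theta_{h,i}(a)+\sum_{j\ne i}\theta_{h,ij}(a,x_j)\Big\}
\end{equation}
is everywhere within a factor $\exp(\pm e_h)$ of a linear combination of members of $\cD$. The coefficients of this combination must have absolute sum at most $p^{C_1}$, for a constant $C_1$ fixed in the proof of Lemma~\ref{dict}. They need not be known.

\begin{lemma}\label{oracle}
Fix $K$ and $A$. We are given a dictionary, a set $T$ with $|T|\le K$, a membership test for a set $G$ of values of $Y=X_{V\setminus T}$, and $\zeta>0$. With a number of operations and tests polynomial in $p$, $|\cD|$ and $1/\zeta$, one can compute a map from $y$ to a distribution $\beta_y$ on $H$-tuples such that
\begin{equation}\label{oraclebound}
\E\big[\one_G\,\rho_s(q_h^Y,b)^\kappa\big]\le C\delta^A\,\E[\one_G\,e_h]+\zeta .
\end{equation}
Here $(h,X)$ follows \eqref{model} and $b\sim\beta_Y$. The bound always holds with $\delta=1$. It also holds with any $\delta\in[1/(2p),1/2]$ that bounds the interactions within $T$ of all components. The constant $C$ does not depend on $A$, and evaluating $\beta_y$ does not require the test for $G$.
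\end{lemma}

Comparing the lists obtained at $x_i=a$ and at $x_i=0$ gives information on the interactions of variable $i$. The \emph{scales} are the numbers $\gamma=\lambda,\lambda/2,\lambda/4,\dots$, down to the first one that is at most $1/p$. For given $h,i,a$, put
\[
N_\gamma=\{j:\ \max_b|\theta_{h,ij}(a,b)|\ge\gamma\},\qquad\text{so that}\quad |N_\gamma|\le\lambda/\gamma .
\]

\begin{lemma}\label{screen}
Suppose that $\nu_ge_g\le m$ for all $g$. For each $(i,a)$ one can compute maps $x\mapsto F_\gamma(x)\subseteq V$, one for each scale, with $|F_\gamma(x)|\le C/\gamma$. They are constructed and evaluated in time polynomial in $p$, $|\cD|$ and $1/m$. For every $h$ with $\nu_h>m/2$, with probability at least $1/2$ over $X\sim P_h$,
\[
|N_\gamma\setminus F_\gamma(X)|\le
\begin{cases}
C\gamma^{-1/2}&\text{at every scale},\\
C&\text{at every scale }\gamma\ge\gamma_h:=C(m/\nu_h)^c .
\end{cases}
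\]
\end{lemma}

These sets indicate which cell monomials matter in \eqref{odds}. Sampling monomials accordingly gives a new dictionary for which $m$ is halved, and the step can be repeated.

\begin{lemma}\label{dict}
For every $m\in(0,1]$, a dictionary with $\nu_he_h\le m$ for all $h$ can be computed in time polynomial in $p/m$.
\end{lemma}

\begin{lemma}\label{components}
For every $\eta\in(0,1/2)$, one can compute in time polynomial in $p/\eta$ a list of potentials of width at most $\Lambda$ with the following property. For each $h$ with $\nu_h\ge\eta$, some member $\hat q$ satisfies $\max_x|\hat q(x)-q_h(x)|\le\eta$.
\end{lemma}

\subsection{Composite likelihood}

It remains to choose among the candidates. Their normalising constants are unavailable, so we use the conditional composite likelihood of Besag (1975). For a positive table $f$, let
\[
\mathcal L(f)=-\E\sum_{j\in V}\log f(X_j\mid X_{V\setminus j}),\qquad X\sim P,
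\]
where the conditional probabilities are those of the distribution proportional to $f$.

\begin{lemma}\label{select}
There is a constant $C_2$ with the following property. Let $f=\sum_gf_g$ be a sum of at most $H$ tables $f_g=\exp(c_g+\hat q_g)$, where each $c_g$ is a number and each $\hat q_g$ has width at most $\Lambda$. If $\mathcal L(f)\le\mathcal L(P)+(\varepsilon/p)^{C_2}$, then the mixture of the $\pi(\hat q_g)$ with weights $\E[f_g(X)/f(X)]$ satisfies (i) and (ii) of Theorem~\ref{main}.
\end{lemma}

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1.} Estimation of a mixture of log-linear models.
\begin{enumerate}
\item Start from the cell monomials of bounded degree. Alternate forecasting, screening and sampling of monomials for $O(\log(p/\varepsilon))$ rounds (Lemmas~\ref{oracle}--\ref{dict}).
\item Compute the list of Lemma~\ref{components} with $\eta=(\varepsilon/p)^C$.
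\item Form all sums $f$ of at most $H$ tables $\exp(c_g+\hat q_g)$, with $\hat q_g$ in the list, $c_g\in\eta\mathbb Z$ and $|c_g|\le Cp+\log(1/\eta)$. Keep the one minimising the sample version of $\mathcal L$.
\item Return its potentials, with the sample means of $f_g/f$ as weights.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{main}]
One candidate is everywhere within a factor $e^{\pm2\eta}$ of $\sum_{\nu_h\ge\eta}\nu_hP_h$. By \eqref{flip} and its analogue for the candidates, all the conditional probabilities involved are bounded below. Hence this candidate has $\mathcal L(f)\le\mathcal L(P)+Cp\eta$. By Hoeffding's inequality, polynomially many observations estimate $\mathcal L$ and the weights within $\eta$ for all candidates. Now apply Lemma~\ref{select} with $\varepsilon/2$.
\end{proof}

\section{Discussion}

Theorem~\ref{main} shows that mixing a fixed number of pairwise log-linear models preserves their polynomial-time learnability. The only restriction on the components is the width bound already used for a single model. Lemma~\ref{select} also shows that a conditional composite likelihood, followed by re-estimation of the weights, determines the whole mixture even when the dependence is long-range. We make no claim about the composite posterior of Aliverti and Dunson (2020), which is built from bivariate margins.

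The algorithm is not a practical one. Its exponent comes from Ramsey's theorem and from compactness arguments, and we have not tried to compute it. Natural next questions are the true dependence of the exponent on $H$ and $\lambda$, components with interactions of higher order, and robustness to misspecification.

\appendix
\section{Appendix}

We use one fact from real algebraic geometry: a positive semialgebraic function of $\sigma>0$ is bounded below by a power of $\sigma$ near zero (Bochnak et al., 1998, Section 2.6). We call this the \emph{power bound}.

\subsection*{Elimination of components}

Let $\cM_t(q)$ be the space of tables $fe^q$, where $f$ is a linear combination of cell monomials of degree at most $t$. Given $q$, a variable $j$ and a level $a\ne0$, an \emph{elimination step based on $q$} maps a table $u$ on $T$ to the table
\[
\exp\{q(0,\cdot)-q(a,\cdot)\}\,u(a,\cdot)-u(0,\cdot)
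\]
on $T\setminus j$, where the first argument is $x_j$. It acts on a term $fe^{q'}$ by
\begin{equation}\label{step}
fe^{q'}\longmapsto f(a,\cdot)e^{q'(0,\cdot)+\xi}-f(0,\cdot)e^{q'(0,\cdot)},\qquad \xi=(q'-q)(a,\cdot)-(q'-q)(0,\cdot).
\end{equation}
The function $\xi$ is a constant plus main effects, so both new terms keep the interactions of $q'$. If $q'$ has the same interactions as $q$, then $\xi$ is constant and the two terms merge. If $q'=q$, the degree of $f$ drops.

Consequently, spaces $\cM_t(q_1),\dots,\cM_t(q_r)$ can be annihilated in turn. When the turn of $q_g$ comes, the image of $\cM_t(q_g)$ lies in a bounded sum of spaces $\cM_t$ with the interactions of $q_g$. Each of these is removed by $t+1$ steps, which do not split the others. We call this procedure an \emph{elimination}. It uses a number of variables bounded in terms of $r$ and $t$, and the levels can be chosen freely. Its coefficients are Laurent polynomials in $z(q_1,\dots,q_r)$.

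For $\cA\subseteq\{1,\dots,r\}$, an \emph{annihilator} is a table-valued polynomial in $z(q_1,\dots,q_r)$ that is orthogonal to $\cM_t(q_g)$ for all $g\notin\cA$, identically in the potentials.

\begin{lemma}\label{separate}
There is $L=L(r,t,d)$ with the following property. Suppose that, for all $g\in\cA$ and $g'\notin\cA$, the potentials $q_g$ and $q_{g'}$ differ in $L$ coefficients with disjoint supports. If $u\in\sum_{g\in\cA}\cM_t(q_g)$ and $u(0)\ne0$, then the value of some annihilator at these potentials is not orthogonal to $u$.
\end{lemma}

\begin{proof}
Choose many disjoint groups of variables, of equal bounded size. Each group should contain, for every pair $g\in\cA$, $g'\notin\cA$, the support of a coefficient at which that pair differs. Set the other variables to zero, and treat each group as one variable with more levels. The potentials remain pairwise, and now $q_g$ and $q_{g'}$ have different main effects at every variable.

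By Ramsey's theorem, after setting further variables to zero, the sign of the difference between corresponding coefficients of two potentials depends only on the levels, and not on the variables $j$ or $j<k$. Write $u$ as a sum of terms $fe^q$ with distinct potentials. By Ramsey's theorem again, we may assume that whether a cell monomial occurs in $f$ depends only on its sequence of levels. Since $u(0)\ne0$, some $f$ is nonzero, and its top-degree part stays nonzero as long as $t$ variables remain. If $L$ is large, enough variables remain for the bounded number of steps below.

Say that potentials with the same interactions form a \emph{class}. Order each class lexicographically by the vector of main effects at a variable. This order is the same at all variables. Fix a class containing a nonzero term, and call its largest nonzero term \emph{leading}. Consider two kinds of step at the first remaining variable.
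\begin{enumerate}
\item[(a)] The step is based on a potential of the leading class whose main effects there differ from those of the leading term. Choose a level at which they differ. The potentials of the class are unchanged, and the top-degree part of the leading term is multiplied by $e^\xi-1\ne0$.
\item[(b)] The step is based on a potential of another class. Choose the level so that $\xi$ is not constant. The main effects of $\xi$ are the same for all terms of the leading class. They are lexicographically positive at every remaining variable, or negative at every one. The leading term is accordingly replaced by the first or the second of its two images in \eqref{step}.
\end{enumerate}
After either step, the leading term is still strictly larger than the other terms of its class at every remaining variable. Its top-degree part has been multiplied by a nonzero constant.

Eliminate the spaces $\cM_t(q_{g'})$, $g'\notin\cA$, beginning with those in the leading class. This takes steps of type (a) and then of type (b). Next remove the terms of the other classes from the image of $u$, one class at a time, by steps of type (b). Finally remove the smaller terms of the leading class by steps of type (a). A single nonzero term is left. Evaluating at a cell where it does not vanish, and clearing denominators, gives the annihilator.
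\end{proof}

\begin{proof}[Proof of Lemma~\ref{lists}]
Consider $2H$ admissible potentials $(\tilde q,b)$, and put $L=L(2H,t,d)$ and $s=HL+t$. Choose a nonempty set $\cA$ of members of $\tilde q$. For each pair consisting of a potential in $\cA$ and one outside it, choose $L$ main effects at distinct variables. Let $Q$ be the product of the squared differences of the corresponding entries of $z$. For the moment, set all unchosen variables to zero, so that the number of variables is bounded independently of $T$.

The annihilators form a finitely generated module over the polynomial ring. Let the rows of $N$ be generators. Let the columns of $U$ be the tables $\phi e^{\tilde q_g}$, with $g\in\cA$ and $\phi$ a cell monomial of degree at most $t$. Let $u_0$ be the row of their values at the zero cell, and put $G=NU$. If $Q>0$, Lemma~\ref{separate} gives $\ker G\subseteq\ker u_0$. Therefore the norm of
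\[
u_0-u_0G^\top(GG^\top+\eta I)^{-1}G
\]
decreases to zero as $\eta\downarrow0$. By Dini's theorem the convergence is uniform on each compact set $\{Q\ge\sigma\}$. By the power bound, the norm is below any prescribed constant throughout $\{Q>0\}$ when $\eta=cQ^k$, for suitable $c$ and $k$.

Suppose that an admissible $q'$ is obtained from $\tilde q_g$, $g\in\cA$, by changing the main effects of at most $t$ variables. Then $e^{q'}=Uw$ with $\|w\|\le C$ and $u_0w=1$. It follows that the annihilator
\[
Q\det(GG^\top+\eta I)\,u_0G^\top(GG^\top+\eta I)^{-1}N
\]
has inner product at least $cQ^{k'}$ with $e^{q'}$, where $k'$ does not depend on $T$. If instead $g\notin\cA$, the inner product is zero. Let $F(\tilde q,b)$ be the sum of these annihilators over all choices.

Let $\tau=\rho_{HL}(\tilde q_h,b)$, and suppose $\tau>0$. Join two of the $2H$ potentials if their main effects differ by at least $\tau/H$ at fewer than $L$ variables. The connected component of $\tilde q_h$ contains no member of $b$. Taking it as $\cA$, one of our choices has $Q\ge c\tau^{k''}$, with $k''$ independent of $T$. Moreover, $e^{q_h}$ is within $C\rho_t(q_h,\tilde q_h)$ of a table $e^{q'}$ as above, and $\rho_s(q_h,b)\le\tau+\rho_t(q_h,\tilde q_h)$. Hence, with $\kappa$ independent of $T$,
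\begin{equation}\label{gain}
\langle F(\tilde q,b),\pi(q_h)\rangle\ge c\,\rho_s(q_h,b)^\kappa-C\rho_t(q_h,\tilde q_h).
\end{equation}

Write $F(\tilde q,b)=\sum_\alpha z(\tilde q)^\alpha F_\alpha(b)$. Each $F_\alpha(b)$ is orthogonal to all the spaces $\cM_t(b_g)$. Let $\beta_v$ minimise $\max_\alpha|\int\langle F_\alpha(b),v\rangle\,d\beta(b)|$. Since $|\langle F_\alpha(\tilde q),\pi(q_h)\rangle|\le C\rho_t(q_h,\tilde q_h)$, calibration gives $|\int\langle F_\alpha(\tilde q),v\rangle\,d\mu|\le C\zeta$. The normalised law of $\tilde q$ thus shows that the minimum is at most $C\zeta/\int d\mu$. Using calibration again,
\[
\iint\langle F(\tilde q,b),\pi(q_h)\rangle\,d\mu\,d\beta_v\le\sum_\alpha\int z(\tilde q)^\alpha d\mu\int\langle F_\alpha(b),v\rangle\,d\beta_v+C\zeta\le C\zeta .
\]
Together with \eqref{gain}, this proves the bound. To compute the rule, restrict $b$ to a grid of mesh $c\zeta'$ and solve a linear program.
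\end{proof}

\subsection*{Weakly interacting variables}

More than $H$ nonzero functions on $H$ points cannot be pairwise orthogonal. The next lemma is a polynomial certificate of this fact that tolerates relative errors.

\begin{lemma}\label{gram}
Consider at most $H$ indices $g$, each owning $20H$ blocks $i$. Let $\tilde Z=(\tilde Z_{gi})$ range over a bounded set of complex arrays, and let $R$ be the product of $|\tilde Z_{gi}|^2$ over the pairs in which $g$ owns $i$. There are polynomials $\Gamma_{ii'}$ in $\tilde Z$ and its conjugate such that
\[
\operatorname{Re}\sum_{i<i'}\Gamma_{ii'}Z_i\overline{Z_{i'}}\ge R^C
\]
whenever, for some $g$, $|Z_i-\tilde Z_{gi}|\le|\tilde Z_{gi}|/2$ for all $i$.
\end{lemma}

\begin{proof}
Assume $R>0$ and put $Y_{gi}=|\tilde Z_{gi}|^2$. Consider the assignments of disjoint sets of blocks that give $20H$ blocks to $g$ and $20H-1$ to every other index. The value $x$ of an assignment is the product of the corresponding entries of $Y$. Let $x_g>0$ be the largest value. For a large constant $k$, the rational function $\tau_g=\sum x^{k+1}/\sum x^k$, with sums over these assignments, lies in $[x_g/2,x_g]$. Put
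\[
S_i=\sum_gY_{gi}/\tau_g,\qquad w_{gi}=\frac{Y_{gi}}{\tau_gS_i},\qquad \alpha_{gi}=\frac{\overline{\tilde Z_{gi}}}{\tau_gS_i}.
\]
Suppose that block $i$ goes to $g$ in an assignment of value $x_g$. Moving it to $g'$ shows that $x_{g'}\ge x_gY_{g'i}/Y_{gi}$. Thus $w_{gi}\ge1/(2H)$, and so $w_g:=\sum_iw_{gi}\ge10$.

The Hermitian form
\[
\sum_{g'}\tau_{g'}\Big\{\Big|\sum_i\alpha_{g'i}Z_i\Big|^2-\sum_i|\alpha_{g'i}Z_i|^2\Big\}
\]
has no diagonal terms. For $Z$ as in the statement, $\operatorname{Re}(\alpha_{gi}Z_i)\ge w_{gi}/2$ and $\tau_{g'}|\alpha_{g'i}Z_i|^2\le\frac94\tau_gw_{gi}w_{g'i}$. Since $\sum_{g'}w_{g'i}=1$, the form is at least $\tau_g(w_g^2-9w_g)/4\ge\tau_g\ge cR^C$. Its denominators are polynomials in $Y$ with nonnegative coefficients, each at least $cR^C$. Multiply by these denominators and by a constant multiple of $R$. The resulting inequality also holds at $R=0$.
\end{proof}

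\begin{proof}[Proof of Lemma~\ref{weak}]
Rescale $\mu$ so that $m=1$, and put $\omega=\rho_{s_0}(q_h,b^\circ)^{\kappa_0}$. We take $t_*=s_0+t_H$, for integers $0=t_0<\dots<t_H$ with $t_1>s_0$ that are specified in Step 4.

The polynomial $\psi$ will interpolate the exponential at $n$ nodes of $[-\Lambda,\Lambda]$, counted with multiplicity. Its coefficients are bounded in terms of $n$, and its error at $\theta$ is at most $e^\Lambda/n!$ times the product of the distances from $\theta$ to the nodes. For large $n$ the resulting $\tilde q$ is admissible. We always include the main effects of $b^\circ$ as nodes of multiplicity at least $\kappa_0$. This puts a factor $\omega$ in the error bound for $q_h$ at all but $s_0$ variables.

\medskip\noindent\emph{Step 1: ideals.} Suppose that, for some $A$ and some size of $T$, there is a counterexample for every $D$. Along this sequence $\delta\to0$, since otherwise the nodes of $b^\circ$ with a large fixed multiplicity would suffice along a subsequence. Fix a nonprincipal ultrafilter on the indices $D$. Numbers are now sequences modulo this ultrafilter, while degrees, exponents and the constants $c,C$ remain ordinary numbers. Let
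\[
\cO=\{x:|x|\le\delta^{-c}\text{ for all }c>0\},\qquad \fm=\{x:|x|\le\delta^c\text{ for some }c>0\}.
\]
Elements of $\cO\setminus\fm$ are invertible in $\cO$, so $\cO/\fm$ is a field. Call the elements of $\delta^A\fm$ \emph{negligible}. Let $\cO[\theta]$ be the polynomial ring in the main effects of $q$. By (c), $\int f\{\pi(q_h)-v\}d\mu$ is negligible for each $f\in\cO[\theta]$. Define
\[
I_g=\Big\{f\in\cO[\theta]:\ \int_{h=g}\omega f^{2k}d\mu\text{ is negligible for some }k\ge1\Big\}.
\]
This is a radical ideal, and it contains $\fm[\theta]$ because $\int\omega\,d\mu\le1$. Since $(\cO/\fm)[\theta]$ is Noetherian, $I_g$ is the intersection of finitely many minimal primes, possibly none. We call them the \emph{primes of $g$}.

A main effect $\theta$ is \emph{fixed} in a prime $\fp$ if $\theta-a\in\fp$ for some $a\in\cO$. This value is unique modulo $\fm$. Let $n_g(\fp)$ count the variables at which some main effect of $q_g$ is not fixed. Let $\cN(\fp)$ be the largest set $\cN\subseteq\{1,\dots,H\}$ with $n_g(\fp)\le t_{|\cN|}$ for all $g\in\cN$. It exists because such sets are closed under unions. We claim that
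\begin{equation}\label{claim}
g\in\cN(\fp)\quad\text{for every $g$ and every prime $\fp$ of $g$.}
\end{equation}

Assume this for now. Let $R$ be the monic univariate polynomial whose roots are the fixed values in all these primes. For any $t_H+1$ main effects of $q_g$ at distinct variables, the product of the corresponding $R(\theta)$ lies in every prime of $g$, and hence in $I_g$. Let $R_*$ be the $(t_H+1)$th largest, over $j$, of $\max_a|R(\theta_{h,j}(a))|$. Then $\int\omega R_*^k\,d\mu$ is negligible for large $k$. Add the roots of $R$, truncated to $[-\lambda,\lambda]$, as nodes of multiplicity $k$. This gives $\rho_{t_*}(q_h,\tilde q_h)\le C\omega R_*^k$. The conclusion of the lemma therefore holds for almost all $D$, a contradiction. It remains to prove \eqref{claim}.

\medskip\noindent\emph{Step 2: a polynomial weight.} Take a prime $\fp$ of some $g_*$ that violates \eqref{claim}, with $r=|\cN(\fp)|$ minimal. Write $\cN=\cN(\fp)$. Every $g\notin\cN$ has $n_g(\fp)>t_{r+1}$. Put
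\[
\mu^*(W)=\int_{h\notin\cN}W\,d\mu .
\]
It suffices to find a square $W\notin\fp$ with $\mu^*(W)$ negligible. Indeed, $\omega$ is bounded, so such a $W$ would lie in $I_{g_*}\subseteq\fp$.

Let $g\in\cN$, and let $\fq\subseteq\fp$ be a prime of $g$. A main effect fixed in $\fq$ is fixed in $\fp$ at the same value, so $\cN(\fq)\subseteq\cN$. Minimality of $r$ forces $g\in\cN(\fq)$, and thus $n_g(\fq)\le t_r$. Choose $W_0\notin\fp$ lying in all those primes of members of $\cN$ that are not contained in $\fp$.

Let $a_g$ have as main effects the values fixed in $\fp$, and zero where there is none. For any $t_r+1$ main effects of $q_g$ at distinct variables, the product of $W_0$ and their differences from those of $a_g$ lies in $I_g$. Truncating $a_g$ to $[-\lambda,\lambda]$ only reduces these differences. Hence $\int_{h\in\cN}\omega W_0^{2k}\rho_{t_r}(q_h,a_h)^{2k(t_r+1)}d\mu$ is negligible for large $k$. By Markov's inequality there is $c_0\in(0,1)$ such that
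\begin{equation}\label{bad}
\int_{E}\omega W_0^{2k}\,d\mu\ \text{ is negligible},\qquad E=\{h\in\cN,\ \rho_{t_r}(q_h,a_h)>\delta^{c_0}\}.
\end{equation}

For $g\notin\cN$, choose $s_0+1$ main effects of $q_g$ that are not fixed, at distinct variables. Let $Q_g\notin\fp$ be the product of their differences from the corresponding main effects of all members of $b^\circ$. Then $|Q_g|^{\kappa_0}\le C\omega$ when $h=g$. So $W_1=W_0^{2k}\prod_{g\notin\cN}Q_g^{2\kappa_0}$ is a square outside $\fp$ with $\mu^*(W_1)\in\cO$.

Let $W$ be $W_1$ times any square. We shall find $Q\notin\fp$ with
\begin{equation}\label{contract}
\mu^*(WQ^2)\le\delta^{c_0/2}\mu^*(W)+\text{negligible}.
\end{equation}
Applying this $\lceil2(A+1)/c_0\rceil$ times, starting from $W_1$, completes the proof.

\medskip\noindent\emph{Step 3: the components in $\cN$.} Interpolate at the main effects of $b^\circ$ and of the $a_g$, with a large multiplicity $k'$. For $h\in\cN$ this gives
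\[
\rho_{s_0+t_r}(q_h,\tilde q_h)\le C\omega\,\rho_{t_r}(q_h,a_h)^{k'} .
\]
By \eqref{bad}, the integral of the left side against $W\mu$, over all $h$, is at most $C\mu^*(W)$ plus a negligible term. Apply Lemma~\ref{lists} to $W\mu$ with $t=s_0+t_r$. Call its constants $s'$ and $\kappa'$, enlarging $\kappa'$ so that $\kappa'\ge\kappa_0$. We obtain a tuple $b$ with
\[
\int W\rho_{s'}(q_h,b)^{\kappa'}d\mu\le C\mu^*(W)+\text{negligible}.
\]
Let $\mathcal B$ consist of the potentials having the interactions of some $q_g$ and the main effects of a member of $b$, of a member of $b^\circ$, or of one of the $a_{g'}$. There are at most $3H^2$ of them. Put $e=\rho_{s'}(q_h,\mathcal B)$. On $E$ we have $e^{\kappa'+1}\le C\omega$. Elsewhere on $\{h\in\cN\}$ we have $e^{\kappa'+1}\le\delta^{c_0}\rho_{s'}(q_h,b)^{\kappa'}$. Therefore
\begin{equation}\label{near}
\int_{h\in\cN}We^{\kappa'+1}d\mu\le C\delta^{c_0}\mu^*(W)+\text{negligible}.
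\end{equation}
For some $b'\in\mathcal B$ we can write $\exp(q_h)=\exp(b')\prod_j\{1+u_j(x_j)\}$, where all but $s'$ of the $u_j$ are $O(e)$. Expanding the product shows that $\pi(q_h)$ is within $Ce^{\kappa'+1}$ of $\cM_{s'+\kappa'}(b')$.

\medskip\noindent\emph{Step 4: the other components.} Let $n'$ bound the number of variables needed to eliminate $3H^2$ spaces $\cM_{s'+\kappa'}$. It depends only on $H,d,\lambda,t_r$. Put $n''=20H^2$, and define
\[
t_{r+1}=t_r+s_0+n''(n'+n'').
\]
We can then give each $g\notin\cN$ its own $20H$ blocks of $n'+n''$ variables, all blocks being disjoint. At each variable $j$ of a block owned by $g$, we can choose a level $l_j$ such that $\theta_{g,j}(l_j)$ is not fixed in $\fp$.

To each of these variables attach a pair $(u_j,v_j)$ and the \emph{simple step} $f\mapsto u_jf(l_j,\cdot)-v_jf(0,\cdot)$. On the first $n'$ variables of a block, consider an elimination of all the spaces $\cM_{s'+\kappa'}(b')$, $b'\in\mathcal B$, at the chosen levels, padded with further steps if necessary. All interactions are bounded by $\delta$. So each of its steps is within $O(\delta)$ of a simple step with $u_j\in[e^{-\Lambda},e^\Lambda]$ and $v_j=1$, and we use these pairs.

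For blocks $i<i'$ define a linear functional $F_{ii'}$ as follows. Apply the exact elimination in block $i$, then the simple steps on the rest of block $i$, then the complex conjugates of the simple steps on all of block $i'$. Finally set the other variables to zero.

Choose the last $n''$ pairs of each block $i'$, in increasing order of $i'$, as unit vectors of $\mathbb C^2$ for which $F_{ii'}(v)=0$ for all $i<i'$. This is possible because these are fewer than $n''$ multilinear equations, and the Segre variety $(\mathbb{CP}^1)^{n''}$ meets every linear subspace of codimension at most $n''$.

By Step 3, $|F_{ii'}(\pi(q_h))|\le Ce^{\kappa'+1}$. We also have
\[
F_{ii'}(\pi(q_g))=\pi(q_g)(0)\,Z_{gi}\overline{Z_{gi'}}+O(\delta),\qquad Z_{gi}=\prod_{j\in\text{block }i}\big(u_j\exp\theta_{g,j}(l_j)-v_j\big).
\]
Each factor $u_j\exp\theta-v_j$ can be approximated on $[-\lambda,\lambda]$, with any fixed \emph{relative} error, by a polynomial of bounded degree and coefficients. To see this, suppose first that $|\log|v_j/u_j||\le\Lambda$, and let $\theta_0$ be the principal logarithm of $v_j/u_j$. The factor is then $v_j(\theta-\theta_0)$ times $\{\exp(\theta-\theta_0)-1\}/(\theta-\theta_0)$. The last function is entire and bounded away from zero on this range, so a Taylor polynomial approximates it in the relative sense. In the remaining case the factor itself is bounded away from zero. In both cases its modulus is at least $c|\theta-a|$ for some $a\in[-\lambda,\lambda]$.

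We thus obtain polynomials $\tilde Z_{gi}$, for $g\notin\cN$, to which Lemma~\ref{gram} applies. Its lower bound $R^C$ is at least $cQ^2$, where $Q$ is a product of factors $\theta-a$ in main effects that are not fixed. In particular $Q\notin\fp$.

The functional $\operatorname{Re}\sum_{i<i'}\Gamma_{ii'}F_{ii'}$ is polynomial in the main effects and vanishes at $v$. By calibration, its value at $\pi(q_h)$ has a negligible integral against $W\mu$. That value is at least $cQ^2-C\delta$ when $h\notin\cN$, and at least $-Ce^{\kappa'+1}$ when $h\in\cN$. With \eqref{near}, this gives \eqref{contract}.
\end{proof}

\subsection*{Construction of the dictionary}

\begin{proof}[Proof of Lemma~\ref{oracle}]
Let $\Phi$ consist of all products of at most $D'$ members of $\cD$ and single indicators, evaluated at $x_T=0$, for a large constant $D'$. Let $I$ be the indicator table of $X_T$. We first construct a forecast $\hat v(y)$, with values in a grid of tables with entries in $[0,1]$, such that
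\[
\sum_v\big\|\E[\one_G\one(\hat v(Y)=v)\,\phi(Y)(I-v)]\big\|\le\zeta'\qquad\text{for all }\phi\in\Phi .
\]
Start from a constant forecast and estimate these sums. If one of them may exceed $\zeta'$, we obtain unit vectors $u_v$ with $\E[\one_G\,\phi\,\langle u_{\hat v},I-\hat v\rangle]\ge\zeta'/2$. Replacing $\hat v$ by $\hat v+\zeta'\phi\,u_{\hat v}/2$ lowers $\E[\one_G\|I-\hat v\|^2]$ by at least $\zeta'^2/4$. Truncating to $[0,1]$ and rounding to mesh $c\zeta'^2$ loses at most half of this gain. The procedure therefore stops after $C/\zeta'^2$ updates. Evaluating $\hat v$ only requires replaying the updates, and does not involve $G$. Put $\beta_y=\beta_{\hat v(y)}$, with the rule of Lemma~\ref{lists} for $t=t_*$.

Let $\mu_v$ be the law of $(h,Y)$ restricted to $G\cap\{\hat v=v\}$. Let $\zeta_v$ be the largest calibration error of $v$ under $\mu_v$, over $\phi\in\Phi$. Then $\sum_v\zeta_v\le|\Phi|\zeta'$.

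The dictionary provides admissible potentials $\tilde q_g^y$ with $\rho_0(q_g^y,\tilde q_g^y)\le e_g$. Monomials of bounded degree in $z(\tilde q^y)$, or in the main effects of $q^y$, are combinations of members of $\Phi$ with coefficient sums at most $p^C$. Lemma~\ref{lists}, summed over $v$, now gives \eqref{oraclebound} with $\delta=1$, if $\zeta'$ is small enough.

For the second case, apply Lemma~\ref{lists} with $t=0$. It shows that the hypotheses of Lemma~\ref{weak} hold for $\mu_v$ with
\[
m=C\int e_h\,d\mu_v+p^C\delta^{-A-1}\Big(\zeta_v+\zeta'\int d\mu_v\Big).
\]
Apply Lemma~\ref{lists} with $t=t_*$ to the resulting $\tilde q$, and sum over $v$. Constants depending on $A$ multiply only $\zeta_v$ and $\zeta'$, so they are absorbed by an inverse polynomial choice of $\zeta'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{screen}]
Fix $i$, $a$ and a scale $\gamma$. We run the procedure below twice, and let $F_\gamma$ be the union of the two outputs. In the first run, $\delta=\min(1/2,\gamma^{1/2})$ and $\Delta=H\lambda/\delta$. The graph $\Gamma$ then joins two variables if some component has an interaction between them of modulus greater than $\delta$. In the second run, $\delta=1$, $\Delta=0$ and $\Gamma$ is empty. The graph is unknown to the algorithm, and its degrees are at most $\Delta$.

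Put $k=2s+1$, $M=H^2+1$, $K=kM$ and $\alpha=1/(16kM^3)$. All sets below lie in $V\setminus i$. A \emph{cost} is a function
\[
\chi(U)=\sum_{j\in U}u_j+\sum_{\{j,j'\}\subseteq U}u_{jj'}
\]
with nonnegative coefficients satisfying $\sum_ju_j\le3\lambda/\gamma+k(\Delta+1)$ and $\sum_{j'}u_{jj'}\le\Delta$ for each $j$. A distribution on $k$-sets is \emph{spread} if every cost has mean at most $\alpha$. By linear programming duality, the spread distributions form a polytope with a description of polynomial size.

The indicator of a $k$-set, and each row $(u_{jj'})_{j'}$, can serve as the vertex coefficients of a cost. Hence $M$ independent draws from a spread distribution are disjoint with probability at least $1-M^2\alpha\ge3/4$. For the same reason, the union $U$ of $M-1$ draws satisfies
\begin{equation}\label{spread}
\E\chi(U)\le kM^2\alpha=1/(16M)\qquad\text{for every cost }\chi .
\end{equation}

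\medskip\noindent\emph{The procedure.} For each cell $x$ we choose spread distributions $\sigma_1^x,\dots,\sigma_R^x$ in rounds. Let $w_r^x(U)$ be the probability that the union of $M-1$ draws from $\sigma_r^x$ is $U$. For $|T|\le K$, the \emph{tag} of $x$ at $T$ is the vector $(w_r^x(U))_{U\subseteq T}$, rounded down to multiples of $p^{-K}$. In round $r$ we apply Lemma~\ref{oracle} once for each $T$ and each possible tag $\ell$. The set $G_{T,\ell}$ consists of the $y$ obtained from some $x$ with that tag by deleting $x_T$ and setting $x_i$ arbitrarily.

At the cell $x$, use the map belonging to its tag. Draw a tuple $b$ with $x_i$ set to $a$, and a tuple $b'$ with $x_i$ set to $0$. The $H^2$ differences between the main effects of a member of $b$ and a member of $b'$ are the \emph{candidate rows} on $T$. Each candidate row marks the variables at which it has an entry of modulus at least $2\gamma/3$. Say that $T$ \emph{confirms} a $k$-set $S$ if one of the marked sets differs from $S$ in at most $2s$ elements. The \emph{loss} of $S$ in round $r$ is the probability that $S\cup U$ does not confirm $S$, over $U\sim w_r^x$ and the tuples.

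A marked set cannot be within $2s$ elements of two disjoint $k$-sets. So the union of $M$ disjoint $k$-sets fails to confirm at least one of them. By symmetry, the mean loss under $\sigma_r^x$ is at least $3/(4M)$.

Choose the $\sigma_r^x$ by projected online gradient descent on the spread distributions. For linear losses with at most $p^k$ coordinates in $[0,1]$, its regret against every fixed point of this set is $O(\sqrt{p^kR})$ (Zinkevich, 2003). With $R=Cp^k$, every spread distribution therefore has mean loss at least $1/(2M)$, on average over the rounds.

\emph{Accept} $S$ if its average loss is below $1/(2M)$. If there is no spread distribution, accept every $S$. In either case, no spread distribution is supported on the accepted sets. By the minimax theorem, some cost is at least $\alpha$ on all of them. Find one by linear programming and output
\[
F=\{j:u_j\ge\alpha/(2k)\},\qquad |F|\le C/\gamma .
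\]

Running the procedure at $x$ evaluates each earlier map only at $x$, with $x_i$ altered. Testing membership of $G_{T,\ell}$ requires at most $d^{K+1}$ runs of the earlier rounds. The total time is thus polynomial.

\medskip\noindent\emph{Few variables are missed.} Suppose that every $k$-set $S\subseteq N_\gamma$ that is independent in $\Gamma$ is accepted. Let $n=|N_\gamma\setminus F|>k$. For a uniform $k$-subset of $N_\gamma\setminus F$, the sum of its $u_{jj'}$ plus its number of edges has mean at most $k^2\Delta/(n-1)$. If this were below $\alpha/2$, some independent subset would have cost below $\alpha$. Hence $n\le C(\Delta+1)$.

Now fix such an $S$. Call $U$ \emph{clean} if it is independent and avoids both $N_{\gamma/3}$ and the neighbours of $S$. A single cost is at least $1$ on all other $U$. By \eqref{spread}, these have probability at most $1/(16M)$ in each round.

Say that a \emph{failure} occurs if $b$ or $b'$ is at $\rho_s$-distance more than $\gamma/8$ from the corresponding conditional potential of component $h$. Without a failure, some candidate row is within $\gamma/4$ of $(\theta_{h,ij}(a,\cdot))_{j\in T}$ at all but $2s$ variables. For clean $U$, the set $T=S\cup U$ then confirms $S$. Thus $S$ is accepted unless the probability of a clean $U$ with a failure, averaged over the rounds, is at least $1/(4M)$.

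Consider one round, and let $\ell_U$ be the entry of the tag $\ell$ at $U$. By \eqref{flip}, Markov's inequality and \eqref{oraclebound}, the mean of that probability over $X\sim P_h$ is at most
\[
\frac{C}{\nu_h\gamma^\kappa}\sum_{U\text{ clean}}\ \sum_\ell(\ell_U+p^{-K})\Big\{\delta^A\sum_g\nu_ge_gP_g(G_{S\cup U,\ell})+\zeta\Big\}.
\]
By \eqref{flip} again, $P_g(G_{T,\ell})$ is at most $C$ times the $P_g$-probability of the tag $\ell$. Also $\sum_U\{w_r^x(U)+p^{-K}\}\le2$. For an inverse polynomial $\zeta$, the display is therefore at most $C\gamma^{-\kappa}\delta^Am/\nu_h$.

There are at most $(\lambda/\gamma)^k$ sets $S$. So the bound $n\le C(\Delta+1)$ fails with probability at most
\[
C\gamma^{-k-\kappa}\delta^Am/\nu_h .
\]
In the first run, the sum of these probabilities over all scales is at most $1/4$ when $A$ is large, because $m/\nu_h<2$. In the second run, their sum over the scales $\gamma\ge C(m/\nu_h)^{1/(k+\kappa)}$ is at most $1/4$.
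\end{proof}

\begin{proof}[Proof of Lemma~\ref{dict}]
By Taylor's theorem, the cell monomials of degree at most a large constant $k_1$ form a dictionary with errors at most $1$. This settles $m=1$. We now pass from $m$ to $m/2$, always retaining these monomials. They suffice for the components with $\nu_h\le m/2$.

For each $(i,a)$ apply Lemma~\ref{screen}. Draw enough observations $X$ that, for each remaining $h$, one of them satisfies its conclusion. Each observation does so with probability at least $m/4$. For each $X$ put
\[
w_j=1/p+\sum_\gamma\gamma\,\one\{j\in F_\gamma(X)\},\qquad\text{so that}\quad\sum_jw_j\le C\log p .
\]
Draw $(p/m)^C$ random cell monomials. In each one, independently for each $j\ne i$, include either no factor or the factor $\one(x_j=b)$, with probabilities proportional to $1$ and $2e^\lambda w_j$. The new dictionary consists of the retained monomials and their products with the drawn ones.

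Fix $h$ and a good $X$, and put $\vartheta_j=\max_b|\theta_{h,ij}(a,b)|$. The \emph{scale of $j$} is the largest scale not exceeding $\vartheta_j$, if there is one. Let $J$ be the set of $j$ whose scale $\gamma$ satisfies $\gamma<\gamma_h$ and $j\notin F_\gamma$. Then
\[
\sum_{j\in J}\vartheta_j\le\sum_{\gamma<\gamma_h}2\gamma\cdot C\gamma^{-1/2}\le C\gamma_h^{1/2}.
\]
The Taylor polynomial of degree $k_1$ thus approximates the factor of \eqref{odds} coming from $J$ within $C(C\gamma_h^{1/2})^{k_1}/k_1!$. For large $k_1$, this is an arbitrarily small multiple of $m/\nu_h$.

For the other variables we claim that
\begin{equation}\label{ratio}
\prod_{j\notin J}\max\{1,\vartheta_j/(2w_j)\}\le p^C .
\end{equation}
Only variables of scale at least $\gamma_h$ contribute. Suppose that such a $j$ lies in $F_\gamma$ for some scale $\gamma\in[\gamma_h,\vartheta_j]$. Its factor is then at most $2^{n_j}$, where $n_j$ counts the scales $\gamma\ge\gamma_h$ with $j\in N_\gamma\setminus F_\gamma$. By Lemma~\ref{screen}, $\sum_jn_j\le C\log p$. All the remaining variables are missed at the smallest scale that is at least $\gamma_h$. There are at most $C$ of them, and each contributes at most $\lambda p$. This proves \eqref{ratio}.

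Expand $\prod_{j\notin J}\{1+\sum_b(e^{\theta_{h,ij}(a,b)}-1)\one(x_j=b)\}$. By \eqref{ratio} and the bound on $\sum_jw_j$, each coefficient has modulus at most $p^C$ times the probability of drawing its monomial. By Hoeffding's inequality and a union bound over the $d^p$ cells, the importance-weighted average of the draws approximates this product uniformly, within a small multiple of $m$. This is Maurey's sampling argument (Pisier, 1981).

Multiplying the two approximations, and the constant $\exp\theta_{h,i}(a)$, gives $e_h\le m/(2\nu_h)$ with coefficient sum at most $p^{C_1}$. Neither $C_1$ nor the bound on the size of the new dictionary depends on the old dictionary. Hence $O(\log(2/m))$ rounds take polynomial time.
\end{proof}

\subsection*{Recovery and selection}

\begin{lemma}\label{groups}
Let $q_1,\dots,q_r$, $r\le2H$, be potentials on $V$ of width at most $\Lambda$, and let $\eta\in(0,1/2)$. There are disjoint sets $B,S$ of size at most $C$, a number $W\in[1,(p/\eta)^C]$, and a partition of the potentials into groups, with the following properties on the cells with $x_B=0$.
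\begin{enumerate}
\item[(a)] Two potentials in the same group differ by at most $\eta/W$ in total over all coefficients.
\item[(b)] For every value $y$ of the variables outside $B\cup S$, and any choice of one potential from each group, the tables $\exp(q_g^y)$ on $S$ form a matrix with least singular value at least $1/W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=L(r,0,d)$. By Lemma~\ref{separate}, potentials that differ pairwise in $L$ coefficients with disjoint supports have linearly independent tables $e^q$. Suppose that they are admissible and that all these differences are at least $\sigma\le1/2$. By compactness and the power bound, the least singular value is then at least $\sigma^k$, for a constant $k\ge1$.

For each pair of potentials, consider the differences of their main effects and of their interactions as two families. There are $n<r^2$ families. Put $\sigma_0=1/2$ and $\sigma_{l+1}=\eta(\sigma_l/2)^k/(pd)^2$. Put also $L_{n+1}=L$ and $L_l=L+2nL_{l+1}$. Call a family \emph{large at level $l$} if it has $L_l$ members of modulus at least $\sigma_l$ with disjoint supports. A large family stays large as $l$ increases. So for some $l\le n$, no family changes status between $l$ and $l+1$.

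For each family that is not large, put into $B$ a maximal system of disjoint supports of members of modulus at least $\sigma_{l+1}$. Then $|B|\le2nL_{l+1}$. Each large family still has $L$ members of modulus at least $\sigma_l$ with disjoint supports avoiding $B$. Let $S$ be the union of these supports.

Group two potentials together if neither of their families is large. This relation is transitive because $2\sigma_{l+1}<\sigma_l$, and (a) holds with $W=(2/\sigma_l)^k$. For any other pair, either the family of interactions is large, or conditioning on $y$ changes each difference of main effects by at most $p\sigma_{l+1}\le\sigma_l/2$. This gives (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{components}]
\emph{Rows.} The \emph{row} of a variable consists of all coefficients involving it. We first show that, for any $\eta'\in(0,1/2)$, one can compute for each variable a list of rows in time polynomial in $p/\eta'$. The list will approximate within $\eta'$ the row of every component of weight at least $\eta'$.

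Fix $(i,a)$ and put $\gamma=\eta'/(9p^4)$ and $K=(H^2+1)^2(4s+1)$. Apply Lemma~\ref{dict} with $m$ a small multiple of $\eta'\gamma^\kappa p^{-K}$. Then apply Lemma~\ref{oracle} to all $T\subseteq V\setminus i$ with $|T|\le K$, with $\zeta=m$ and with $G$ the whole space. Form the $H^2$ candidate rows on each $T$ at an observation $X$, as in the proof of Lemma~\ref{screen}. By \eqref{flip} and a union bound, with probability at least $1/2$ over $X\sim P_h$, every $T$ has a candidate within $\gamma$ of the true interactions at all but $2s$ variables. We repeat what follows for enough observations that one of them has this property.

Call a vector indexed by some of the variables \emph{$\tau$-consistent} if, on each subset $T$ of those variables with $|T|\le K$, it is within $\tau$ of a candidate at all but $2s$ variables. Among any $H^2+1$ such vectors, two are within $2\tau$ at all but $4s$ variables. Otherwise, a set $T$ containing $4s+1$ offending variables for each pair would need $H^2+1$ candidates.

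Hence there are at most $H^2$ centres such that every consistent vector is within $2\tau$ of a centre outside $4s$ variables. Specifying the centre, those variables and the rounded values there determines the vector within $4\tau$. So a family of bounded consistent vectors at mutual distances greater than $4\tau$ has size polynomial in $p$ and $1/\tau$.

Build the list by recursively halving the set of variables, with a grid of mesh $\gamma$ for a single variable. Suppose that the lists for two halves approximate the truth within $\tau\ge\gamma$. Concatenate their members in all ways, and keep the $2\tau$-consistent vectors. Then retain a maximal subfamily at mutual distances greater than $8\tau$. It has polynomial size and approximates the truth within $9\tau$. The final error is at most $9p^4\gamma=\eta'$. Combining the levels $a$, and taking the main effects from a grid, gives the lists of rows.

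\medskip\noindent\emph{Components.} Let $\eta_1=(\eta/p)^C$ for a large $C$. Apply Lemma~\ref{groups} to $q_1,\dots,q_H$ with accuracy $\eta_1$. Compute the row lists with $\eta'$ a small multiple of $\eta_1/(pW)$, using the known upper bound on $W$. Call a component \emph{visible} if its weight is at least $\eta'$.

Fix $h$ with $\nu_h\ge\eta$. Enumerate all choices of $B$, of $S$, and of listed rows on $B\cup S$ for at most $H$ potentials. One choice approximates a visible representative of each group that has one, with $h$ representing its own group.

For this choice, let $F_y$ be the table on $S$ of least norm that has inner product $1$ with the approximation of $\exp(q_h^y)$, and $0$ with those of the other representatives. By Lemma~\ref{groups}(b), its norm is at most $2W$. For other choices, set $F_y=0$ whenever it does not exist or exceeds the known bound. Invisible components contribute at most $CW\eta'$ to the expectation below. So Lemma~\ref{groups}(a) and \eqref{flip} give, for every $\phi$ bounded by a constant,
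\[
\E\big[\one(X_B=0)F_Y(X_S)\,\phi(Y)\big]=\bar\nu\,\E_{P_h}[\phi(Y)\mid X_{B\cup S}=0]+O(\eta_1),
\]
where $\bar\nu\ge c\eta$ does not depend on $\phi$.

For each $j\notin B\cup S$ and each listed row of $j$ of width at most $\Lambda$, let $\phi$ be the negative conditional log-likelihood of $Y_j$ under that row, with $x_{B\cup S}=0$. Keep the row minimising the sample version of the left side. Its mean Kullback--Leibler divergence from the true conditional distribution is at most $C\eta_1/\eta$. The log-odds are bounded, so their mean squared error is also at most $C\eta_1/\eta$.

An interaction with $k\notin B\cup S$ is the difference between the log-odds at $y_k=b$ and at $y_k=0$. By \eqref{flip}, its error is at most $C(\eta_1/\eta)^{1/2}$. The main effects then have error at most $Cp(\eta_1/\eta)^{1/2}$. Take the coefficients involving $B\cup S$ from the enumerated rows, and each other coefficient from a selected row containing it. Discard the result if its width exceeds $\Lambda$. For the correct choice, it is uniformly within $\eta$ of $q_h$.
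\end{proof}

\begin{proof}[Proof of Lemma~\ref{select}]
Let $\zeta=(\varepsilon/p)^{C_2}$ and $R=P/f$. The difference $\mathcal L(f)-\mathcal L(P)$ is the sum over $j$ of the mean divergences between conditional distributions of $X_j$. These distributions are bounded below. Writing $x^j$ for $x$ with $x_j$ set to zero, Pinsker's inequality gives
\begin{equation}\label{local}
\sum_xf(x)|R(x^j)-R(x)|=\sum_xP(x)\Big|\frac{R(x^j)}{R(x)}-1\Big|\le C\sqrt\zeta .
\end{equation}

Apply Lemma~\ref{groups} to the true and fitted potentials together, with $\eta$ a small multiple of $\varepsilon$. Choose $C_2$ so that $W\sqrt\zeta\le\eta$. Let $y$ denote the variables outside $B\cup S$, and put $R_0(y)=R(0,y)$. Setting the variables of $B\cup S$ to zero one at a time, \eqref{local} and the analogue of \eqref{flip} for $f$ give
\begin{equation}\label{const}
\|P-R_0f\|_1\le C\sqrt\zeta .
\end{equation}

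For fixed $y$ and $x_B=0$, the table $P-R_0f$ on $S$ is a combination of the tables $\exp(q_h^y)$ and $\exp(\hat q_g^y)$. Its coefficients are $\nu_hP_h(0,y)$ and $-R_0(y)f_g(0,y)$. Replacing each potential by a representative of its group causes a total error of at most $C\eta/W$. By Lemma~\ref{groups}(b),
\begin{equation}\label{match}
\sum_y\Big|\sum_{h\in\cA}\nu_hP_h(0,y)-R_0(y)\sum_{g\in\cA}f_g(0,y)\Big|\le C\eta
\end{equation}
for each group $\cA$. The two inner sums run over its true and its fitted members.

A true component gives mass at least $c\nu_h$ to the first inner sum. So if $\nu_h\ge\varepsilon$, its group has a fitted member. This proves (ii).

Let $g$ be a fitted member of $\cA$. By Lemma~\ref{groups}(a), each inner sum in \eqref{match} is a constant multiple of $f_g(0,y)$, up to a factor $1\pm C\eta$. For the fitted sum the multiple is at least $1$. Hence there is $a_g\ge0$ with $\sum_yf_g(0,y)|R_0(y)-a_g|\le C\eta$.

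The analogue of \eqref{flip} for $f_g$ extends this bound to all cells. With \eqref{const}, it gives $\|Rf_g-a_gf_g\|_1\le C\eta$. The table $Rf_g=Pf_g/f$ has total mass $\hat\nu_g=\E[f_g/f]$, and $a_gf_g$ is a multiple of $\pi(\hat q_g)$. Therefore $\|Rf_g-\hat\nu_g\pi(\hat q_g)\|_1\le C\eta$. Since $\sum_gRf_g=P$, summing over $g$ proves (i).
\end{proof}

\section*{References}
\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}\small

Aliverti, E. and Dunson, D. B. (2020). Composite mixture of log-linear models for categorical data. arXiv:2004.01462.

Anandkumar, A., Hsu, D., Huang, F. and Kakade, S. M. (2012). Learning high-dimensional mixtures of graphical models. arXiv:1203.0697.

Besag, J. (1975). Statistical analysis of non-lattice data. \emph{The Statistician}, 24, 179--195.

Bochnak, J., Coste, M. and Roy, M.-F. (1998). \emph{Real Algebraic Geometry}. Springer.

Bresler, G. (2015). Efficiently learning Ising models on arbitrary graphs. \emph{STOC}.

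Dikmen, O. (2015). Learning mixtures of Ising models using pseudolikelihood. arXiv:1506.02510.

Dunson, D. B. and Xing, C. (2009). Nonparametric Bayes modeling of multivariate categorical data. \emph{Journal of the American Statistical Association}, 104, 1042--1051.

Feldman, J., O'Donnell, R. and Servedio, R. A. (2008). Learning mixtures of product distributions over discrete domains. \emph{SIAM Journal on Computing}, 37, 1536--1564.

H\'ebert-Johnson, \'U., Kim, M. P., Reingold, O. and Rothblum, G. N. (2018). Multicalibration: calibration for the (computationally-identifiable) masses. \emph{ICML}.

Jayakumar, A., Shukla, S., Vuffray, M., Lokhov, A. Y. and Misra, S. (2026). Computationally sufficient statistics for Ising models. arXiv:2602.12449.

Klivans, A. and Meka, R. (2017). Learning graphical models using multiplicative weights. \emph{FOCS}.

Koehler, F., Lee, H. and Vuong, T.-D. (2024). Efficiently learning and sampling multimodal distributions with data-based initialization. arXiv:2411.09117.

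Liu, A. and Moitra, A. (2021). Settling the robust learnability of mixtures of Gaussians. \emph{STOC}.

Miao, Z., Chen, Y.-C. and Dobra, A. (2023). Bayesian finite mixtures of Ising models. arXiv:2305.00588.

Moitra, A. and Valiant, G. (2010). Settling the polynomial learnability of mixtures of Gaussians. \emph{FOCS}.

Pisier, G. (1981). Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle 1980--1981}, \'Ecole Polytechnique.

Sood, M. and Shah, D. (2026). Learning mixtures of exponential family. arXiv:2611.15698.

Vuffray, M., Misra, S., Lokhov, A. Y. and Chertkov, M. (2016). Interaction screening: efficient and sample-optimal learning of Ising models. \emph{NeurIPS}.

Wu, S., Sanghavi, S. and Dimakis, A. G. (2019). Sparse logistic regression learns all discrete pairwise graphical models. \emph{NeurIPS}.

Zinkevich, M. (2003). Online convex programming and generalized infinitesimal gradient ascent. \emph{ICML}.

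\endgroup
\end{document}
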